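\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\lec}{\lesssim}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}
\title{Justification of the Benney equations for free-surface 2D Euler flow with vorticity of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the shallow water limit of the two-dimensional Euler equations with gravity and a free surface, when the vorticity $\omega$ is of order one. If $\omega\,\partial_z\omega<0$, we prove Sobolev bounds on a time interval independent of the aspect ratio $\varepsilon$, and convergence to the Benney equations at the rate $\varepsilon^2$. If the sign is reversed at the free surface, we show that the approximation fails, even near convex shear flows.
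\end{abstract}

\section{Introduction}
We are interested in the limit $\e\to0$ in the free-surface Euler equations
\begin{equation}\label{euler}
D_tu+\p_xp=0,\qquad \e^2D_tw+\p_zp=-g,\qquad \p_xu+\p_zw=0
\end{equation}
in $\Omega(t)=\{x\in\TT,\ 0<z<h(t,x)\}$, where $\TT=\mathbb{R}/2\pi\mathbb{Z}$. Here $D_t=\p_t+u\p_x+w\p_z$, the constant $g>0$ is gravity, and $\e$ is the ratio of the depth to the horizontal length scale. There is no surface tension, so the boundary conditions are
\begin{equation}\label{bc}
w=0\ \text{ on }\{z=0\},\qquad p=0\ \text{ and }\ h_t+uh_x=w\ \text{ on }\{z=h\}.
\end{equation}
The vorticity is $\omega=\p_zu-\e^2\p_xw$. For $\e=0$ the pressure equals $g(h-z)$, and one obtains the long wave equations of Benney \cite{Be},
\begin{equation}\label{benney}
\p_tu+u\p_xu+w\p_zu+gh_x=0,\qquad w=-\int_0^z\p_xu\,dz',\qquad h_t+\p_x\int_0^hu\,dz=0 .
\end{equation}

For irrotational flows, \eqref{benney} reduces to the Saint-Venant system. That limit was justified for analytic data in \cite{KN}, and in Sobolev spaces in \cite{AL,Ig}. Castro and Lannes \cite{CL} allow vorticity, but in their scaling $\p_zu=O(\e)$, so the limit is again the Saint-Venant system. Shear of order one is admitted in \cite{BD}, for a stratified fluid with an added diffusion.

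If the free surface is replaced by a rigid lid, the limit was justified by Grenier \cite{G1}, Brenier \cite{Br}, and Masmoudi and Wong \cite{MW} under the Rayleigh condition $\p_z\omega\ne0$. Without a stability condition the limiting system is ill-posed \cite{R,HN}. For the system \eqref{benney} itself, see \cite{Z} for its integrable structure, \cite{T,CEGP,DM} for its hyperbolicity and Cauchy problem, and \cite{IKZ} for analytic solutions of a related model. To our knowledge, the derivation of \eqref{benney} from \eqref{euler}--\eqref{bc} in Sobolev spaces, for nonconstant vorticity of order one, has remained open.

In this paper we give such a derivation under the condition
\begin{equation}\label{sign}
\omega\,\p_z\omega<0\qquad\text{in }\overline{\Omega(0)},
\end{equation}
with no smallness assumption on the shear or on the surface. The condition says that the magnitude of the vorticity decreases towards the surface, as in a river. We also show that the Rayleigh condition alone is not enough. Near a shear flow $\bar u(z)$ of depth one, with no inflection point and with $\bar u'(1)\neq0$, the approximation is valid if and only if \eqref{sign} holds. We do not treat the borderline case $\bar u'(1)=0$, the stability of profiles with inflection points, or three-dimensional flows.

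Our estimates share some features with the scheme of Kukavica and O\.za\'nski \cite{KO}. They assume that the vorticity is more regular than the velocity requires, and use the Cauchy invariance to pass this regularity to the particle map. The extra regularity is localized by a cutoff, and static div-curl estimates reduce the problem to a tangential estimate. We use extra regularity of the vorticity to recover the derivative that $w$ loses as $\e\to0$.

Our vorticity estimate uses the weight $(u-u|_{z=h})/\p_z\omega$. Weights of this type go back to Arnold \cite{Ar} and underlie the rigid lid results above; see \cite{Y} for the related linear theory with a free surface. The new point is to measure $u$ relative to the local velocity of the surface. This removes all interaction between the vorticity estimate and the free boundary. The weight then vanishes on the surface, and we show that the nonlinear estimates still close.

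The failure of the approximation comes from the instability of wind-driven currents studied in \cite{MSY,Sh}; see \cite{LZ} for a rigorous spectral theory with surface tension. We include a proof of the linear instability, and pass to the nonlinear problem by the method of Grenier \cite{G2}.

Section~\ref{sec_prelim} contains the notation and the main theorems. In Section~\ref{sec_proof} we prove the uniform bounds through div-curl, pressure, and tangential estimates. Convergence is proved in Section~\ref{sec_conv}, and the instability in Section~\ref{sec_sharp}.

\section{Preliminaries}\label{sec_prelim}
\subsection{Flattened coordinates and the main theorems}
Let $y=z/h$ and $\Omega=\TT\times(0,1)$. We regard every function on the fluid domain also as a function of $(t,x,y)$. The symbols $\p_t,\p_x,\p_z$ denote Eulerian derivatives, while
\[
\p_0=\p_t+yh_t\p_z,\qquad \p_1=\p_x+yh_x\p_z,\qquad \p_2=h\p_z
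\]
are the derivatives in the variables $(t,x,y)$. We write $\nabla=(\p_1,\p_2)$ and $\p^\alpha=\p_1^{\alpha_1}\p_2^{\alpha_2}$. The norms of $H^k(\Omega)$ and $H^k(\TT)$ are $\|\cdot\|_k$ and $|\cdot|_k$. An integral without a domain is taken over $\Omega(t)$ with respect to $dx\,dz$, so that $\ddt\int f=\int D_tf$. We have
\[
D_t=\p_0+u\p_1+b\p_2,\qquad b=h^{-1}(w-yh_t-yuh_x),
\]
and $b=0$ for $y=0,1$.

Fix an integer $s\ge6$. Set $v=(u,\e w)$, $\rho=(1-y)^{1/2}$, and
\begin{equation}\label{norms}
N=1+|h|_s+\|v\|_s+\|\omega\|_{s-1}+\|\rho\nabla^s\omega\|_0,\qquad L=|h|_{s-1}+\|v\|_{s-1}.
\end{equation}
Thus $\omega$ has as many derivatives as $v$ away from the surface. The reflection $(x,u)\mapsto(-x,-u)$ changes the sign of $\omega$, so it suffices to consider \eqref{sign} in the form
\begin{equation}\tag{$R_\sigma$}
h\ge\sigma,\qquad \omega\ge\sigma,\qquad \p_z\omega\le-\sigma,
\end{equation}
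where $\sigma>0$. By smooth data we mean $C^\infty$ functions $h_0>0$ and $u_0$, with $w_0=-\int_0^z\p_xu_0\,dz'$.

We use the standard local theory for fixed $\e>0$. Smooth data satisfying the Rayleigh--Taylor condition $a:=-\p_zp|_{z=h}>0$ generate a unique smooth solution. It can be continued as long as $|h|_s+\|v\|_s$ is bounded and $h$ and $a$ are bounded away from zero. See \cite[Theorems 1.1 and 1.2]{WZZZ}, which are stated on the line and hold with the same proof on $\TT$, and also \cite{CS,IPTT}.

\begin{thm}[Uniform bounds]\label{T1}
Given $M,\sigma>0$, there exist $T,\e_0,C>0$ with the following property. If $0<\e\le\e_0$ and smooth data satisfy $N(0)\le M$ and $(R_{2\sigma})$, then the solution of \eqref{euler}--\eqref{bc} exists on $[0,T]$. On this interval it satisfies $N\le C$, $a\ge g/2$, and $(R_\sigma)$.
\end{thm}

We call a solution $(\tilde h,\tilde u)$ of \eqref{benney} on $[0,T_*]$ \emph{regular} if $|\tilde h|_s+\|\tilde u\|_s$ is bounded, and $\tilde h>0$ and $\p_z\tilde u>0>\p_z^2\tilde u$ up to the boundary, for all $t\in[0,T_*]$. In the next theorem, $u$ and $\tilde u$ are compared as functions on $\Omega$, each in its own flattened coordinates.

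\begin{thm}[Convergence]\label{T2}
{\rm (i)} For smooth data with $\p_zu_0>0>\p_z^2u_0$, the system \eqref{benney} has a unique regular solution on some time interval.

{\rm (ii)} Let $(\tilde h,\tilde u)$ be a regular solution on $[0,T_*]$, and let $M>0$. There exist $C,\delta_0>0$ such that, for smooth data with $N(0)\le M$ and
\[
\delta:=\e^2+|h_0-\tilde h(0)|_1+\|u_0-\tilde u(0)\|_1\le\delta_0,
\]
the solution of \eqref{euler}--\eqref{bc} exists on $[0,T_*]$ and satisfies
\[
N\le C,\qquad |h-\tilde h|_0+\|u-\tilde u\|_0\le C\delta .
\]
\end{thm}

In particular, if both systems start from the same smooth data, the error is $O(\e^2)$ for as long as the solution of \eqref{benney} stays regular. Every shear flow $h=1$, $u=\bar u(z)$ is a steady solution of both systems.

\begin{thm}[Failure for the opposite sign]\label{T3}
Let $\bar u\in C^\infty([0,2])$ satisfy $\bar u'(1)\bar u''(1)>0$. Assume that $\bar u'\ne0$ at every point of $[0,1]$ where $\bar u=\bar u(1)$. Then there exist $\nu>0$ and a sequence $\e\to0$ with the following property. For every $m\in\mathbb N$ and all small $\e$ in the sequence, there are smooth data with
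\[
\|h_0-1\|_{C^m}+\|u_0-\bar u\|_{C^m}+\|w_0\|_{C^m}\le\e^m
\]
for which \eqref{euler}--\eqref{bc} has no smooth solution satisfying $|h-1|\le\nu$ on $[0,C_m\e|\log\e|]$. The constant $C_m$ does not depend on $\e$.
\end{thm}

Suppose that $\bar u''\neq0$ on $[0,1]$. If $\bar u'(1)\bar u''(1)<0$, then $\bar u'\bar u''<0$ on all of $[0,1]$, and Theorem~\ref{T2} applies. If $\bar u'(1)\bar u''(1)>0$, then the second assumption of Theorem~\ref{T3} holds automatically. This is the dichotomy announced in the introduction.

\subsection{Product and commutator estimates}
We use the embedding $H^2(\Omega)\subset L^\infty$ and the classical inequalities
\begin{align}
\|\p^\alpha f_1\,\p^\beta f_2\|_0&\lec\|f_1\|_{L^\infty}\|f_2\|_k+\|f_1\|_k\|f_2\|_{L^\infty},&&|\alpha|+|\beta|=k,\label{moser}\\
\|[\p^\alpha,f_1]f_2\|_0&\lec\|\nabla f_1\|_{L^\infty}\|f_2\|_{k-1}+\|f_1\|_k\|f_2\|_{L^\infty},&&|\alpha|=k,\label{comm1}\\
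\|[\p^\alpha,f_1]f_2\|_0&\lec\|f_1\|_{s-2}\|f_2\|_{k-1},&&|\alpha|=k\le s-2,\label{comm2}
\end{align}
as well as their analogues on $\TT$.

\subsection{Properties of the change of variables}
For $|\alpha|=s$, the Leibniz rule gives
\begin{equation}\label{leibniz}
\p^\alpha D_tf=D_t\p^\alpha f+\p^\alpha u\,\p_1f+\p^\alpha b\,\p_2f+\MM^\alpha(f),
\end{equation}
where
\[
\MM^\alpha(f)=\sum_{0<\beta<\alpha}\binom{\alpha}{\beta}\bigl(\p^\beta u\,\p^{\alpha-\beta}\p_1f+\p^\beta b\,\p^{\alpha-\beta}\p_2f\bigr).
\]
We write $\MM=\MM^{(s,0)}$. Following Alinhac \cite{Al}, we set
\[
Z=\p_1^sh,\qquad f^\sharp=\p_1^sf-yZ\,\p_zf .
\]
Then
\begin{gather}
\p_xf^\sharp=(\p_xf)^\sharp+C_x(f),\qquad \p_zf^\sharp=(\p_zf)^\sharp+C_z(f),\label{good1}\\
D_tf^\sharp+u^\sharp\p_xf+w^\sharp\p_zf=(D_tf)^\sharp+C_t(f),\label{good2}
\end{gather}
where, for $\bullet\in\{x,z\}$,
\[
C_\bullet(f)=\sum_{j=1}^{s-1}\binom sj\p_\bullet(y\p_1^jh)\,\p_1^{s-j}\p_zf,\qquad C_t(f)=\MM(z)\p_zf-\MM(f).
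\]
To obtain \eqref{good1}, apply $\p_1^s$ to $\p_2f=h\p_zf$ and to $\p_1f=\p_xf+yh_x\p_zf$. For \eqref{good2}, write \eqref{leibniz} with $\alpha=(s,0)$ for $f$ and for $z=yh$, noting that $D_tz=w$. Multiply the second identity by $\p_zf$ and subtract it from the first, which eliminates $\p_1^sb$. Then use
\begin{equation}\label{Dtdz}
D_t\p_zf=\p_zD_tf-\p_zu\,\p_xf-\p_zw\,\p_zf .
\end{equation}

\section{Proof of the uniform bounds}\label{sec_proof}
We first describe the idea. The equation for $U=u^\sharp$ contains the term $W\p_zu$, where $W=w^\sharp$. The usual energy controls only $\e W$, so this term is of size $\e^{-1}$.

In two dimensions the Cauchy invariance says that $\omega$ is constant along particle paths:
\begin{equation}\label{cauchy}
D_t\omega=0 .
\end{equation}
A vertical displacement $\Xi$ of the particles therefore changes the vorticity by $\Theta=-\Xi\,\p_z\omega$. So a bound on $\Theta=\omega^\sharp$ is a bound on the displacement, whose time derivative is the uncontrolled quantity $W$. We add to the energy the term
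\[
\int\frac{u-u|_{z=h}}{\p_z\omega}\,\Theta^2=\int(u-u|_{z=h})\,\p_z\omega\,\Xi^2 .
\]
It plays the role of a Rayleigh--Taylor term for the interior material curves, and it is positive under \eqref{sign}. Its time derivative cancels the contribution of $W\p_zu$.

We shall prove the following estimate, which is linear in the highest norm.

\begin{prop}\label{P}
Given $L_0,\sigma>0$, there exist $C,\e_0>0$ such that every smooth solution with $\e\le\e_0$ which satisfies $L\le L_0$ and $(R_\sigma)$ on $[0,T]$ obeys
\[
N(t)\le Ce^{Ct}N(0),\qquad a\ge g/2,\qquad |h_t|_{s-1}+\|\p_0v\|_{s-1}+\|\p_0\omega\|_{s-2}\le CN
\]
on $[0,T]$.
\end{prop}

Until the end of its proof, implicit constants depend only on $s,g,L_0,\sigma$. To state estimates at two levels at once, we let $m\in\{s-1,s\}$ and put $N_{s-1}=1$ and $N_s=N$. Note that $\|\omega\|_{m-1}\lec N_m$.

\subsection{Div-curl and vorticity estimates}
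The divergence condition and \eqref{bc} give
\begin{equation}\label{wb}
\p_2w=-h\p_1u+yh_x\p_2u,\qquad h_t=-\p_1\Bigl(h\int_0^1u\,dy\Bigr),\qquad \p_2(hb)=-h_t-\p_1(hu).
\end{equation}
Since $w=b=0$ at $y=0$ and $b=0$ at $y=1$, it follows from \eqref{moser} that
\begin{equation}\label{wb_est}
|h_t|_{m-1}+\|(w,b)\|_{m-1}+\|\p_2(w,b)\|_{m-1}\lec N_m,\qquad |b|\lec\rho^2 .
\end{equation}

Next, the curl and the divergence of $v$ satisfy
\[
\p_2v_1+\e yh_x\p_2v_2=h\omega+\e h\p_1v_2,\qquad \p_2v_2-\e yh_x\p_2v_1=-\e h\p_1v_1 .
\]
This is a linear system for $\p_2v$ with determinant $1+\e^2y^2h_x^2$. Hence $\p_2v=\mathcal A\p_1v+\mathcal B\omega$, where $\|(\mathcal A,\mathcal B)\|_{m-1}\lec1+|h|_m$. For $|\alpha|=s-1$, the estimate \eqref{comm1} gives
\[
\|\p^\alpha\p_2v\|_0\lec\|\p^\alpha\p_1v\|_0+1+|h|_s+\|\omega\|_{s-1}.
\]
By induction on $\alpha_2$ we obtain the static estimate
\begin{equation}\label{divcurl}
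\|v\|_s\lec1+\|\p_1^sv\|_0+|h|_s+\|\omega\|_{s-1}.
\end{equation}

We turn to the vorticity. The terms of $\MM^\alpha(f)$ with $|\beta|=1$ are $O(|\nabla^sf|)$ pointwise. For the other terms, we apply \eqref{moser} with $k=s-3$ to $\nabla^2(u,b)$ and $\nabla^2f$. This bounds them in $L^2$ by $C(\|f\|_{s-1}+N\|f\|_4)$. Therefore
\begin{equation}\label{M_est}
\|\MM^\alpha(v)\|_0+\|\MM^\alpha(z)\|_0+\|\rho\MM^\alpha(\omega)\|_0\lec N .
\end{equation}
If $|\alpha|\le s-1$, then \eqref{cauchy} and \eqref{comm1} give $\|D_t\p^\alpha\omega\|_0\lec N$. If $|\alpha|=s$ and $\alpha_2\ge1$, then $\|\p^\alpha b\|_0\lec N$ by \eqref{wb_est}, and \eqref{leibniz} gives $\|\rho D_t\p^\alpha\omega\|_0\lec N$. Also $D_t\rho^2=-b=O(\rho^2)$. Thus
\begin{equation}\label{vort}
\ddt E_\omega\lec N^2,\qquad\text{where}\quad E_\omega=\sum_{|\alpha|\le s-1}\int|\p^\alpha\omega|^2+\sum_{|\alpha|=s,\ \alpha_2\ge1}\int\rho^2|\p^\alpha\omega|^2 .
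\end{equation}
The only derivatives left to estimate are $\p_1^sh$, $\p_1^sv$, and $\p_1^s\omega$.

\subsection{Pressure estimate}
Let $\pi=p-g(h-z)$ and $\nabla_\e=(\p_x,\e^{-1}\p_z)$. We show that
\begin{equation}\label{pressure}
\|\nabla_\e\pi\|_{m-1}\lec N_m .
\end{equation}
The Euler equations read $\p_tv+G+\nabla_\e\pi=0$ and $\nabla_\e\cdot v=0$, where
\[
G=u\p_xv+w\p_zv+(gh_x,0),\qquad \|G\|_{m-1}\lec N_m .
\]
Hence $\int(\nabla_\e\pi+G)\cdot\nabla_\e\chi=0$ for all $\chi$ vanishing on the surface. Put $P=(\p_1\pi,\e^{-1}\p_2\pi)$. Then
\[
\nabla_\e\pi=BP,\qquad B=\begin{pmatrix}1&-\e yh_x/h\\0&1/h\end{pmatrix}.
\]
With $A=hB^TB$ and $\widetilde G=hB^TG$, we get
\begin{equation}\label{weak}
\int_\Omega(AP+\widetilde G)\cdot(\p_1\chi,\e^{-1}\p_2\chi)\,dx\,dy=0 .
\end{equation}
The matrix $A$ is uniformly positive definite, and $\|A\|_{m-1}+\|\widetilde G\|_{m-1}\lec N_m$.

Since $\pi=0$ at $y=1$, we may take $\chi=\p_1^{2k}\pi$. This gives
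\[
\|\p_1^kP\|_0\lec\|\widetilde G\|_k+\|[\p_1^k,A]P\|_0 .
\]
Each normal derivative can be traded for a tangential one by means of
\[
\p_2P_1=\e\p_1P_2,\qquad \p_2(AP+\widetilde G)_2=-\e\p_1(AP+\widetilde G)_1 ,
\]
because $A_{22}\gtrsim1$. Consequently,
\[
\|P\|_k\lec\|\widetilde G\|_k+\|P\|_{k-1}+\max_{|\alpha|=k}\|[\p^\alpha,A]P\|_0 ,
\]
where the last two terms are absent for $k=0$. Induction and \eqref{comm2} give $\|P\|_k\lec\|\widetilde G\|_k$ for $k\le s-2$. Then \eqref{comm1} gives $\|P\|_{s-1}\lec N$, and \eqref{pressure} follows.

\subsection{Time derivatives}
The equations, together with \eqref{wb_est} and \eqref{pressure}, yield
\begin{equation}\label{time}
\|\p_0v\|_{m-1}+\|\p_0\omega\|_{m-2}\lec N_m .
\end{equation}
Differentiating the first identity in \eqref{wb}, we also get $\|\p_0w\|_{s-3}\lec1$. The function $\p_0\pi$ satisfies \eqref{weak} with $\widetilde G$ replaced by $\p_0\widetilde G+(\p_0A)P$, which is bounded in $H^{s-3}$. Thus $\|\p_0P\|_{s-3}\lec1$. Since $a=g-\e h^{-1}P_2|_{y=1}$, we conclude that
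\begin{equation}\label{taylor}
|a-g|+|a_x|+|a_t|\lec\e .
\end{equation}
In particular $a\ge g/2$ if $\e_0$ is small.

\subsection{A weighted energy estimate}
The next lemma is used for the tangential derivatives and again for differences of solutions.

Let $\e\in[0,1]$, and let $(h,u,w)$ satisfy the divergence condition and the kinematic conditions in \eqref{bc}. Let $\hat u$ and $r$ be functions on $\Omega(t)$, let $a$ be a function of $(t,x)$, and put
\[
c=\hat u|_{z=h},\qquad \theta=\hat u-c,\qquad K=\theta/r .
\]
Assume that, for some constant $\Lambda$,
\begin{equation}\label{hyp}
\Lambda^{-1}\le h,\ a,\ K/\rho^2\le\Lambda,\qquad |D_tK|\le\Lambda K,\qquad |r|,\ |\p_x\hat u|,\ |c|,\ |c_x|,\ |a_t|,\ |a_x|\le\Lambda .
\end{equation}
Consider Lipschitz solutions of
\begin{equation}\label{lin}
\begin{aligned}
D_tU+W\p_z\hat u+\p_xQ&=F_1,&\qquad D_t\Theta+Wr&=F_4,\\
\e^2D_tW+\p_zQ&=\e F_2,&\Theta-\p_zU+\e^2\p_xW&=F_5+\e F_6,\\
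\p_xU+\p_zW&=F_3,
\end{aligned}
\end{equation}
with $W=0$ on $\{z=0\}$ and
\begin{equation}\label{linbc}
Q=aZ,\qquad Z_t+cZ_x=W-h_xU+F_7\qquad\text{on }\{z=h\}.
\end{equation}

\begin{lemma}\label{L}
Let
\begin{gather*}
E=\int\bigl(U^2+\e^2W^2+K\Theta^2\bigr)+\int_\TT aZ^2dx,\\
\mathcal F=\|(F_1,F_2,F_3,\rho F_4,F_5,\rho\p_xF_5,F_6)\|_0+|F_7|_0 .
\end{gather*}
Then $E'\le C(E+\mathcal F^2+\|Q\|_0\|F_3\|_0)$, where $C$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Write $\mathcal R$ for any term bounded by the right-hand side of the claim. The left column of \eqref{lin} gives
\[
\frac12\ddt\int(U^2+\e^2W^2)=-\int UW\p_z\hat u-\int_\TT Q(W-h_xU)|_{z=h}\,dx+\mathcal R .
\]
By \eqref{linbc}, the boundary integral equals
\[
\frac12\ddt\int_\TT aZ^2dx-\frac12\int_\TT\bigl(a_t+(ac)_x\bigr)Z^2dx-\int_\TT aZF_7\,dx .
\]
Hence
\begin{equation}\label{idA}
\frac12\ddt\Bigl(\int(U^2+\e^2W^2)+\int_\TT aZ^2dx\Bigr)=-\int UW\p_z\hat u+\mathcal R .
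\end{equation}
Since $Kr=\theta$, the right column of \eqref{lin} gives
\[
\frac12\ddt\int K\Theta^2=-\int\theta W\Theta+\mathcal R=-\int\theta W(\p_zU-\e^2\p_xW)-\int\theta WF_5+\mathcal R .
\]
In the first integral on the right we use
\[
W(\p_zU-\e^2\p_xW)=\p_z(UW)+\tfrac12\p_x(U^2-\e^2W^2)-UF_3
\]
and integrate by parts. There are no boundary terms, because $\theta=0$ on the surface, while the bottom is horizontal and $W=0$ there. As $\p_z\theta=\p_z\hat u$, we find
\[
-\int\theta W(\p_zU-\e^2\p_xW)=\int UW\p_z\hat u+\mathcal R .
\]
This cancels the integral on the right of \eqref{idA}.

For the remaining term, let $\Psi=\int_0^zU\,dz'$, so that $W=\int_0^zF_3\,dz'-\p_x\Psi$. Then
\[
\int\theta WF_5=\int\theta F_5\int_0^zF_3\,dz'+\int\Psi\,\p_x(\theta F_5)=\mathcal R ,
\]
since $|\theta|\le\Lambda^2\rho^2$ and $\|\Psi\|_0\le\Lambda\|U\|_0$.
\end{proof}

\subsection{Tangential estimates}
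We apply Lemma~\ref{L} with
\[
(U,W,Q,\Theta)=(u^\sharp,w^\sharp,p^\sharp,\omega^\sharp),\qquad Z=\p_1^sh,\qquad \hat u=u,\qquad r=\p_z\omega,
\]
and with the Rayleigh--Taylor coefficient $a$.

We first verify \eqref{hyp}. For small $\e_0$ we have $\p_zu=\omega+\e\p_xv_2\ge\sigma/2$. Thus $-\theta$ is comparable to $\rho^2$, and so is $K$, by $(R_\sigma)$. By \eqref{Dtdz} and \eqref{cauchy}, $D_tr$ is bounded. The function $D_t\theta$ vanishes on the surface, since $\theta$ does and the surface is material. Moreover,
\[
\p_zD_t\theta=-\p_z\p_x\pi-c_x\p_zu
\]
is bounded, by \eqref{pressure}. Hence $|D_t\theta|\lec\rho^2$ and $|D_tK|\lec K$. The bounds on $a$ follow from \eqref{taylor}.

Next we identify the sources. We apply \eqref{good1}--\eqref{good2} to \eqref{euler}, to \eqref{cauchy}, and to the definition of $\omega$. Since $C_\bullet(p)=C_\bullet(\pi)$, we obtain \eqref{lin} with
\begin{align*}
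F_1&=C_t(u)+C_x(\pi)-U\p_xu,\\
F_2&=C_t(v_2)+\e^{-1}C_z(\pi)-U\p_xv_2-\e W\p_zw,\\
F_3&=C_x(u)+C_z(w),\\
F_4&=C_t(\omega)-U\p_x\omega,\\
F_5&=-\frac1h\sum_{j=1}^{s-1}\binom sj\p_1^jh\,\p_1^{s-j}\omega,\\
F_6&=\e C_x(w)-\frac1h\sum_{j=1}^{s-1}\binom sj\p_1^jh\,\p_1^{s-j}\p_xv_2 .
\end{align*}
Here we split $C_z(u)$ between $F_5$ and $F_6$, using $\p_zu=\omega+\e\p_xv_2$.

On the bottom $W=\p_1^sw=0$. On the surface $p=0$, so $Q=aZ$. Applying $\p_1^s$ to $h_t+ch_x=w|_{y=1}$ gives the second condition in \eqref{linbc}, with
\[
F_7=Z(\p_zw-h_x\p_zu)|_{y=1}-\sum_{j=1}^{s-1}\binom sj\p_1^jc\,\p_1^{s-j+1}h .
\]

We now estimate the sources. By definition, $\|(U,\e W,\rho\Theta)\|_0+|Z|_0\lec N$. By \eqref{moser} with $k=s-2$,
\begin{equation}\label{C_est}
\|C_x(f)\|_0+\|C_z(f)\|_0\lec\|\p_zf\|_{s-1}+N\|\p_zf\|_3 .
\end{equation}
The right side is $O(N)$ for $f=u$ and $f=w$, by \eqref{wb_est}. It is $O(\e N)$ for $f=\pi$, by \eqref{pressure}. Together with \eqref{M_est}, this bounds $F_1,F_2,F_3$, and $\rho F_4$ in $L^2$ by $CN$.

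The sums in $F_5$ and $F_6$ are estimated as in \eqref{C_est}, with $\omega$ and $\p_xv_2$ in place of $\p_zf$. The same holds for all terms of $\nabla F_5$ except $sh^{-1}h_x\nabla\p_1^{s-1}\omega$, which is controlled after multiplication by $\rho$. The trace theorem gives $|F_7|_0\lec|h|_s+|c|_{s-1}\lec N$. Thus $\mathcal F\lec N$.

Finally, $p=gh(1-y)+\pi$ and $\p_1\pi=P_1$, so $\|Q\|_0\lec N$. Lemma~\ref{L} now gives
\begin{equation}\label{tang}
E'\lec N^2 .
\end{equation}

\subsection{Final estimates}
\begin{proof}[Proof of Proposition~\ref{P}]
From the definition of $f^\sharp$ we have
\[
|h|_s^2+\|\p_1^sv\|_0^2+\|\rho\p_1^s\omega\|_0^2\lec1+E .
\]
Combined with \eqref{divcurl}, this shows that $1+E+E_\omega$ is comparable to $N^2$. The bound on $N$ follows from \eqref{vort}, \eqref{tang}, and Gronwall's inequality. The other claims are contained in \eqref{wb_est}, \eqref{time}, and \eqref{taylor}.
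\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $L_0=M+1$. The estimate \eqref{pressure} is static, so the data satisfy $a\ge g/2$ for small $\e$, and a smooth solution exists locally. As long as $t\le1$, $L\le L_0$, and $(R_\sigma)$ holds, Proposition~\ref{P} bounds $N$, as well as $\p_0(h,v)$ in $H^{s-1}$ and $\p_0\omega$ in $H^{s-2}\subset C^1$. These bounds depend only on $M$ and $\sigma$. Hence $L$ and the quantities in $(R_\sigma)$ change by at most $Ct$. The conditions therefore persist up to a time $T=T(M,\sigma)$, and the local theory continues the solution up to that time.
\end{proof}

The field $(u,b)$ is uniformly bounded only in $H^{s-1}$. As in \cite{KO}, the particle map is more regular.

\begin{cor}
In the setting of Theorem~\ref{T1}, the flow $\eta$ of $(u,b)$ on $\Omega$ satisfies $\|\rho\nabla^s\eta\|_0\le C$ on $[0,T]$.
\end{cor}

\begin{proof}
By \eqref{wb_est}, $\eta$ is bounded in $H^{s-1}$ and $\rho\circ\eta$ is comparable to $\rho$. Apply $\nabla^s$ to $\omega\circ\eta=\omega_0$ and use $|\p_2\omega|\gtrsim1$. This gives $\|\rho\nabla^s\eta_2\|_0\le C(1+\|\rho\nabla^s\eta_1\|_0)$. Applying $\nabla^s$ to $\p_t\eta_1=u\circ\eta$ gives $\|\rho\nabla^s\p_t\eta_1\|_0\le C(1+\|\rho\nabla^s\eta\|_0)$. Gronwall's inequality concludes the proof.
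\end{proof}

\section{Convergence to the Benney equations}\label{sec_conv}
\subsection{The difference estimate}
Let $(\tilde h,\tilde u)$ be a regular solution of \eqref{benney} on $[0,T_*]$. By the equations, its time derivative is bounded in $H^{s-1}$. We extend $\tilde u$ to $0\le z\le2\tilde h$ by applying a Sobolev extension operator in the variable $z/\tilde h$. On the extended domain we set
\[
\tilde w=-\int_0^z\p_x\tilde u\,dz',\qquad \tilde D_t=\p_t+\tilde u\p_x+\tilde w\p_z,\qquad R=\tilde D_t\tilde u+g\tilde h_x .
\]
Then $R$ and $\tilde D_t\tilde w$ are bounded in $C^2$ in space, and $R=0$ for $z\le\tilde h$. Fix $0<\kappa<\min\tilde h$ such that $\p_z\tilde u$ and $-\p_z^2\tilde u$ have a positive lower bound for $z\le\tilde h+\kappa$.

Let $(h,u,w,p)$ be either a smooth solution as in Proposition~\ref{P}, or a second regular solution of \eqref{benney}, in which case $\e=0$. Assume that $|h-\tilde h|\le\kappa$. Define
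\[
\tilde\pi=\int_z^h\tilde D_t\tilde w\,dz',\qquad \tilde p=g(\tilde h-z)+\e^2\tilde\pi .
\]
Comparing at the same Eulerian point, put
\[
(U,W,Q,\Theta,Z)=(u-\tilde u,\ w-\tilde w,\ p-\tilde p,\ \omega-\p_z\tilde u,\ h-\tilde h).
\]
Note that $\tilde D_t\p_z\tilde u=\p_zR$. Subtracting the equations, we obtain \eqref{lin}--\eqref{linbc} with $\hat u=\tilde u$, $r=\p_z^2\tilde u$, $a=g$, $F_3=F_6=0$, and
\begin{align*}
F_1&=-U\p_x\tilde u-R-\e^2\p_x\tilde\pi,& F_2&=-\e(U\p_x\tilde w+W\p_z\tilde w),\\
F_4&=-U\p_x\p_z\tilde u-\p_zR,& F_5&=-\e^2\p_x\tilde w,\\
F_7&=(\tilde w-\tilde u\tilde h_x-\tilde h_t)|_{z=h}.
\end{align*}
In $\Omega(t)$ we have $|R|+|\p_zR|\le C|Z|$. Also $|F_7|\le C|Z|$, since the expression defining $F_7$ vanishes at $z=\tilde h$. Hence $\mathcal F^2\le C(E+\e^4)$.

The hypotheses \eqref{hyp} hold as before. Indeed, $-\theta$ is comparable to $\rho^2$ by the choice of $\kappa$, the functions $D_tr$ and $\p_zD_t\theta$ are bounded, and $D_t\theta=0$ on the surface. Lemma~\ref{L} gives
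\begin{equation}\label{diff}
E(t)\le C\bigl(E(0)+\e^4\bigr),\qquad t\le T_* .
\end{equation}

\subsection{Proof of Theorem~\ref{T2}}
(i) Solve \eqref{euler}--\eqref{bc} with the given data, which are independent of $\e$. Since $\omega_0=\p_zu_0+O(\e^2)$ in every norm, Theorem~\ref{T1} applies for small $\e$. The functions $(h,u)$ are bounded in $L^\infty_tH^s$, and their time derivatives in $L_t^\infty H^{s-1}$. So a subsequence converges in $C_tH^{s-1}$.

By \eqref{pressure} and $\pi|_{y=1}=0$, we have $\|\pi\|_{s-1}=O(\e)$. Therefore the limit solves \eqref{benney}, and it is regular by $(R_\sigma)$. Uniqueness follows from \eqref{diff} with $\e=0$ and a continuity argument.

(ii) Choose $\sigma$ such that $\tilde h$, $\p_z\tilde u$, and $-\p_z^2\tilde u$ are at least $2\sigma$ on $[0,T_*]$. Let
\[
L_0=1+\sup_{[0,T_*]}\bigl(|\tilde h|_{s-1}+\|\tilde u\|_{s-1}\bigr).
\]
Consider the conditions
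\begin{equation}\label{boot}
L\le L_0,\qquad (R_\sigma),\qquad |h-\tilde h|\le\kappa .
\end{equation}
Suppose that, at some time, $N\le C$ and $|h-\tilde h|_0+\|u-\tilde u\|_0\le C\delta$. By interpolation, $(h,u)-(\tilde h,\tilde u)$ is then $O(\delta^{1/s})$ in $H^{s-1}$. Also $\e\|w\|_{s-1}=O(\e)$, by \eqref{wb}. Consequently $\omega-\p_z\tilde u$ is small in $H^{s-2}\subset C^1$, in the flattened coordinates. So \eqref{boot} holds with strict inequalities if $\delta_0$ is small. In particular this is the case at $t=0$.

On any interval $[0,T]\subset[0,T_*]$ where \eqref{boot} holds, Proposition~\ref{P} gives $N\le C$. At $t=0$ we have $\|U\|_1\le C\delta$, $W=-\int_0^z\p_xU\,dz'$, and $\Theta=\p_zU-\e^2\p_xw$. Thus $E(0)\le C\delta^2$, and \eqref{diff} gives $E\le C\delta^2$ on $[0,T]$. The difference of the flattened velocities is $U+O(|Z|)$, so $|h-\tilde h|_0+\|u-\tilde u\|_0\le C\delta$. Hence \eqref{boot} is strict on $[0,T]$. By continuity and the local theory, we may take $T=T_*$. \qed

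\section{Failure of the approximation}\label{sec_sharp}
In this section we prove Theorem~\ref{T3}. In the variables $(t/\e,x/\e,\e w)$, the system \eqref{euler}--\eqref{bc} becomes the same system with $\e=1$. We work with $\e=1$ until the last step. After a reflection and a Galilean transformation we may assume that
\[
\bar u(1)=0,\qquad \beta:=\bar u'(1)>0,\qquad \bar u''(1)>0 .
\]

\subsection{Linear instability}
Consider the linearization at $\bar u$, and perturbations proportional to $e^{ik(x-ct)}$ with $k\neq0$ and $c\notin\mathbb R$. Let the velocity amplitude be $(\phi',-ik\phi)$. The pressure amplitude is then $\bar u'\phi-(\bar u-c)\phi'$, and the surface amplitude is $\phi(1)/c$. The remaining equations reduce to
\begin{equation}\label{rayleigh}
\phi''-k^2\phi=V\phi,\quad V=\frac{\bar u''}{\bar u-c},\qquad \phi(0)=0,\qquad c^2\phi'(1)=(g-\beta c)\phi(1).
\end{equation}
A nontrivial solution has $\phi(1)\ne0$, and hence a nonzero surface amplitude.

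\begin{lemma}\label{Lin}
For every large $k$, the problem \eqref{rayleigh} has a nontrivial solution with $\im c>0$.
\end{lemma}

\begin{proof}
Let
\[
\mathcal D=\bigl\{c:\ \im c>0,\ \ |c+\sqrt{g/k}\,|\le\tfrac12\sqrt{g/k}\bigr\}.
\]
All implicit constants are uniform for large $k$ and $c\in\mathcal D$. The zeros of $\bar u$ in $[0,1]$ are simple. Choose a cutoff $\chi$ equal to $1$ near them and supported where $\bar u'\ne0$. Then $V$ differs from the derivative of $\chi(\bar u''/\bar u')\log(\bar u-c)$ by a function bounded in $L^1$. So $V$ has a primitive $\Phi$ with
\[
\|\Phi\|_{L^2(0,1)}\lec1,\qquad |\Phi(1)|\lec\log k .
\]

Let $\phi$ solve the differential equation in \eqref{rayleigh} with $\phi(0)=0$ and $\phi'(0)=k$. The function $f=e^{-kz}\phi$ satisfies $f''+2kf'=\Phi'f$. Duhamel's formula and an integration by parts give
\begin{align*}
f'(z)&=ke^{-2kz}+\Phi f-\int_0^ze^{-2k(z-z')}\,\Phi\,(2kf+f')\,dz',\\
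f(z)&=\frac{1-e^{-2kz}}2+\int_0^z\Phi\Bigl(e^{-2k(z-z')}f-\frac{1-e^{-2k(z-z')}}{2k}f'\Bigr)dz' .
\end{align*}
By Young's inequality, the first identity yields
\[
\|f'\|_{L^2}\lec k^{1/2}+\|f\|_{L^\infty}+k^{-1/2}\|f'\|_{L^2}.
\]
The integral in the second is $O(k^{-1/2}\|f\|_{L^\infty}+k^{-1}\|f'\|_{L^2})$. For large $k$, we conclude that
\[
f=\tfrac12(1-e^{-2kz})+O(k^{-1/2}),\qquad |f'(1)|\lec k^{1/2}.
\]
Therefore
\begin{equation}\label{Y}
Y(c):=\phi'(1)/\phi(1)=k+O(k^{1/2}).
\end{equation}
Moreover $|\phi(z)/\phi(1)|\lec e^{-k(1-z)}$ on $[0,1]$, and the reverse inequality holds on $[1/2,1]$.

Multiplying the equation by $\overline\phi$ and integrating, we get
\[
\im Y=\im c\int_0^1\frac{\bar u''}{|\bar u-c|^2}\,\Bigl|\frac{\phi(z)}{\phi(1)}\Bigr|^2dz .
\]
Fix $d\in(0,1/2)$ such that $\bar u'$ and $\bar u''$ are positive on $[1-d,1]$. Since the zeros of $\bar u$ are simple, $\im c\int_0^1|\bar u-c|^{-2}dz\lec1$. So the interval $[0,1-d]$ contributes $O(e^{-2kd})$. On $[1-d,1]$ the integrand is positive, and $\re c=\bar u(z_c)$ for some $z_c=1-O(k^{-1/2})$. On $[z_c-\im c,z_c]$ we have $|\bar u-c|\lec\im c$. Hence, for large $k$,
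\begin{equation}\label{ImY}
\im Y\ge C^{-1}e^{-C\sqrt k}-Ce^{-2kd}>0\qquad\text{on }\mathcal D .
\end{equation}

The last condition in \eqref{rayleigh} is $c^2Y+\beta c-g=0$. It holds if $c$ is a fixed point of
\[
\mathcal T(c)=\frac{-2g}{\sqrt{\beta^2+4gY(c)}-\beta},
\]
where we take the principal square root. By \eqref{Y}, $\mathcal T(c)=-\sqrt{g/k}\,(1+O(k^{-1/2}))$. By \eqref{ImY}, $\im\mathcal T\ge\gamma_k$ on $\mathcal D$ for some $\gamma_k>0$. Thus $\mathcal T$ is a continuous map of the nonempty compact convex set $\mathcal D\cap\{\im c\ge\gamma_k\}$ into itself. Brouwer's theorem gives a fixed point.
\end{proof}

\subsection{Nonlinear instability}
Let $\lambda_*$ be the supremum of the growth rates $k\im c$ over all real $k\ne0$ and all nontrivial solutions of \eqref{rayleigh}. It is positive by Lemma~\ref{Lin}. Solutions of the linearized system satisfy
\[
\ddt\Bigl(\int(U^2+W^2)+g\int Z^2dx\Bigr)=-2\int\bar u'UW ,
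\]
so $\lambda_*\le\frac12\|\bar u'\|_{L^\infty}$. Fix a mode with $k>0$ and $\lambda:=k\im c>\lambda_*/2$.

\emph{Approximate solutions.} Put $\mu=\mu_0e^{\lambda t}$ and $\vartheta=k(x-t\re c)$. For $J\ge1$ we construct, on $0\le z\le2$,
\[
(\tilde h,\tilde u,\tilde w,\tilde p)=(1,\bar u,0,g(1-z))+\sum_{j=1}^J\mu^j(h_j,u_j,w_j,p_j)(\vartheta,z).
\]
The coefficients will be real trigonometric polynomials in $\vartheta$, smooth in $z$, with each $(u_j,w_j)$ divergence free and $w_j=0$ at $z=0$. The term $j=1$ is the real part of the chosen mode, continued to $[0,2]$ by the differential equation.

We insert this sum in \eqref{euler}, and expand the conditions on $z=\tilde h$ about $z=1$. At order $\mu^j$, with $j\ge2$, we obtain the linearized system with sources determined by the previous terms. We solve it separately for each harmonic $e^{il\vartheta}$.

For $l\ne0$, eliminating $p_j$ and $h_j$ gives an inhomogeneous version of \eqref{rayleigh}, with wavenumber $lk$ and speed $\re c+ij\lambda/(lk)$. Its growth rate is $j\lambda>\lambda_*$. Hence the homogeneous problem has only the trivial solution, and the inhomogeneous one is solvable. For $l=0$ we have $w_j=0$, and the equations prescribe $j\lambda u_j$, $j\lambda h_j$, $\p_zp_j$, and $p_j|_{z=1}-gh_j$.

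The momentum equations and the surface conditions now hold up to errors $O(\mu^{J+1})$, together with their derivatives. We subtract the error $\tilde p|_{z=\tilde h}$ from $\tilde p$, so that $\tilde p=0$ on $z=\tilde h$ exactly. There is $\mu_J\in(0,1)$ such that the following hold for $\mu\le\mu_J$: $|\tilde h-1|\le1/2$, $g/2\le-\p_z\tilde p\le2g$, and $\tilde v=(\tilde u,\tilde w)$ and $\tilde p$ are bounded in $C^2$ independently of $J$.

\emph{Comparison.} Let $(h,v,p)$ be a smooth periodic solution with the same data as $(\tilde h,\tilde v)$, and suppose that $h\le2$. Below, integrals in $x$ are averages over the period. We use the relative energy (compare \cite{IPTT})
\[
H=\frac12\int|v-\tilde v|^2-\int\!\!\int_{\tilde h}^h\tilde p\,dz\,dx .
\]
The second term is comparable to the average of $(h-\tilde h)^2$. Let $\mathcal S$ be the error in the momentum equations, and let $\tilde D_t=\p_t+\tilde v\cdot\nabla_{x,z}$. The time derivative of the first term of $H$ equals
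\[
-\int(v-\tilde v)\cdot\bigl((v-\tilde v)\cdot\nabla_{x,z}\tilde v+\mathcal S\bigr)+\int\tilde p\,(h_t+\tilde uh_x-\tilde w)|_{z=h}\,dx .
\]
We apply the divergence theorem to $\tilde p\tilde v$ between the two surfaces, and use $\tilde p|_{z=\tilde h}=0$. This gives
\[
H'=-\int(v-\tilde v)\cdot\bigl((v-\tilde v)\cdot\nabla_{x,z}\tilde v+\mathcal S\bigr)-\int\!\!\int_{\tilde h}^h\tilde D_t\tilde p\,dz\,dx .
\]
On $z=\tilde h$ we have $\tilde D_t\tilde p=\p_z\tilde p\,(\tilde w-\tilde h_t-\tilde u\tilde h_x)=O(\mu^{J+1})$. Also $\p_z\tilde D_t\tilde p$ is bounded independently of $J$. Therefore
\[
H'\le C_0H+C_J\mu^{2J+2}\qquad\text{while }\mu\le\mu_J,
\]
where $C_0$ depends neither on $J$ nor on the solution.

Fix $J$ with $2(J+1)\lambda>C_0$. Since $H(0)=0$, we get $H\le C\mu^{2J+2}$. As $h_1\ne0$, it follows that
\[
\|h-1\|_{L^\infty}\ge C^{-1}\mu-C\mu^2 .
\]
Hence there exist $\mu_*\in(0,\mu_J)$ and $\nu\in(0,1)$, independent of $\mu_0<\mu_*$, such that $\|h-1\|_{L^\infty}\ge2\nu$ at the time $\lambda^{-1}\log(\mu_*/\mu_0)$. So no smooth solution with these data satisfies $|h-1|\le\nu$ up to that time.

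\emph{Return to the original variables.} Let $\e=k/n$ with $n\in\mathbb N$, so that the rescaled data are $2\pi$-periodic in $x$. Take $\mu_0=\e^{2m+2}$. The distance of the data from the shear flow in $C^m$ is $O(\mu_0\e^{-m-1})$, which is at most $\e^m$ for small $\e$. The time above becomes at most $(2m+2)\lambda^{-1}\e|\log\e|$. This proves Theorem~\ref{T3}. \qed

\begin{thebibliography}{WZZZ}\small
\bibitem[Al]{Al} S.~Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989).
\bibitem[AL]{AL} B.~Alvarez-Samaniego and D.~Lannes, Large time existence for 3D water-waves and asymptotics, Invent. Math. 171 (2008).
\bibitem[Ar]{Ar} V.~I.~Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, Soviet Math. Dokl. 6 (1965).
\bibitem[Be]{Be} D.~J.~Benney, Some properties of long nonlinear waves, Stud. Appl. Math. 52 (1973).
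\bibitem[BD]{BD} R.~Bianchini and V.~Duch\^ene, On the hydrostatic limit of stably stratified fluids with isopycnal diffusivity, Comm. Partial Differential Equations 49 (2024).
\bibitem[Br]{Br} Y.~Brenier, Remarks on the derivation of the hydrostatic Euler equations, Bull. Sci. Math. 127 (2003).
\bibitem[CL]{CL} A.~Castro and D.~Lannes, Well-posedness and shallow-water stability for a new Hamiltonian formulation of the water waves equations with vorticity, Indiana Univ. Math. J. 64 (2015).
\bibitem[CEGP]{CEGP} A.~A.~Chesnokov, G.~A.~El, S.~L.~Gavrilyuk, and M.~V.~Pavlov, Stability of shear shallow water flows with free surface, SIAM J. Appl. Math. 77 (2017).
\bibitem[CS]{CS} D.~Coutand and S.~Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, J. Amer. Math. Soc. 20 (2007).
\bibitem[DM]{DM} B.~Di Martino, C.~El Hassanieh, E.~Godlewski, J.~Guillod, and J.~Sainte-Marie, Hyperbolicity of a semi-Lagrangian formulation of the hydrostatic free-surface Euler system, Nonlinearity 38 (2025).
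\bibitem[G1]{G1} E.~Grenier, On the derivation of homogeneous hydrostatic equations, M2AN Math. Model. Numer. Anal. 33 (1999).
\bibitem[G2]{G2} E.~Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem[HN]{HN} D.~Han-Kwan and T.~T.~Nguyen, Ill-posedness of the hydrostatic Euler and singular Vlasov equations, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem[IPTT]{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru, and M.~A.~Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations, arXiv:2309.05625.
\bibitem[IKZ]{IKZ} M.~Ignatova, I.~Kukavica, and M.~Ziane, Local existence of solutions to the free boundary value problem for the primitive equations of the ocean, J. Math. Phys. 53 (2012).
\bibitem[Ig]{Ig} T.~Iguchi, A shallow water approximation for water waves, J. Math. Kyoto Univ. 49 (2009).
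\bibitem[KN]{KN} T.~Kano and T.~Nishida, Sur les ondes de surface de l'eau avec une justification math\'ematique des \'equations des ondes en eau peu profonde, J. Math. Kyoto Univ. 19 (1979).
\bibitem[KO]{KO} I.~Kukavica and W.~S.~O\.za\'nski, Local-in-time existence of free-surface 3D Euler flow with $H^{2+\delta}$ initial vorticity in a neighborhood of the free boundary, arXiv preprint (2021).
\bibitem[LZ]{LZ} X.~Liu and C.~Zeng, Capillary gravity water waves linearized at monotone shear flows: eigenvalues and inviscid damping, arXiv preprint (2021).
\bibitem[MW]{MW} N.~Masmoudi and T.~K.~Wong, On the $H^s$ theory of hydrostatic Euler equations, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem[MSY]{MSY} L.~C.~Morland, P.~G.~Saffman, and H.~C.~Yuen, Waves generated by shear layer instabilities, Proc. Roy. Soc. London A 433 (1991).
\bibitem[R]{R} M.~Renardy, Ill-posedness of the hydrostatic Euler and Navier--Stokes equations, Arch. Ration. Mech. Anal. 194 (2009).
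\bibitem[Sh]{Sh} V.~I.~Shrira, Surface waves on shear currents: solution of the boundary-value problem, J. Fluid Mech. 252 (1993).
\bibitem[T]{T} V.~M.~Teshukov, On Cauchy problem for long wave equations, in: Free Boundary Problems in Continuum Mechanics, Birkh\"auser, 1992.
\bibitem[WZZZ]{WZZZ} C.~Wang, Z.~Zhang, W.~Zhao, and Y.~Zheng, Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary, Mem. Amer. Math. Soc. 270 (2021); arXiv:1507.02478.
\bibitem[Y]{Y} C.-S.~Yih, Surface waves in flowing water, J. Fluid Mech. 51 (1972).
\bibitem[Z]{Z} V.~E.~Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980).
\end{thebibliography}
\end{document}
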